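\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Wg}{\mathcal{W}_g}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fo}{\mathsf{F}}
\newcommand{\lea}{\mathsf{L}}
\newcommand{\La}{\Lambda}
\newcommand{\av}[1]{\Big\langle #1\Big\rangle}
\DeclareMathOperator{\diver}{div}
\allowdisplaybreaks

\title[Coulomb mixtures with collisions]{Mean-field limit with collisions for leader-follower dynamics and other Coulomb mixtures}
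\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ Brownian agents on the torus of dimension two or three, divided into finitely many populations between which they can switch. They interact through the exact Coulomb kernel, with an arbitrary matrix of coefficients: attraction and repulsion may coexist, and the forces need not be reciprocal. Agents that meet merge or annihilate.

\noindent We prove that the empirical measures converge, at an algebraic rate, for as long as the limit system has a smooth positive solution. The noise may vanish like a small negative power of $N$. The limit is not the formal mean-field system. It contains additional local birth and death terms, whose rates are explicit and independent of the noise. For charges of two signs this derives, for all times, the drift-diffusion-Poisson system with Langevin's recombination law. For attractive leaders and repulsive followers it derives a leader-follower system with density-dependent rates.
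\end{abstract}

\maketitle

\section{Introduction}

A large system of interacting agents is usually described by a continuity equation for its density. For Lipschitz interactions this description is justified by the classical mean-field theory \cite{Dob,Sz91}. Albi, Bongini, Rossi and Solombrino \cite{ABRS} extended that theory to followers and leaders who exchange roles, and obtained the system
\begin{equation}\label{eq:ABRS}
\begin{aligned}
\partial_t\rho^{\fo}+\diver(v\rho^{\fo})&=-\alpha_{\fo}\rho^{\fo}+\alpha_{\lea}\rho^{\lea},\\
\partial_t\rho^{\lea}+\diver(v\rho^{\lea})&=\phantom{-}\alpha_{\fo}\rho^{\fo}-\alpha_{\lea}\rho^{\lea},
\end{aligned}
\qquad v=K^{\fo}*\rho^{\fo}+K^{\lea}*\rho^{\lea}.
\end{equation}
Their kernels are Lipschitz and their rates are numbers depending on the global state. They asked for a derivation in which the rates are functions on the state space. For Lipschitz data this was achieved by Morandotti and Solombrino \cite{MS}. The aggregation experiments of \cite{ABRS}, however, oppose attraction to a repulsion which has to be regularized at the origin. This raises a question that goes well beyond the leader-follower setting: what is the mean-field limit of a mixture in which singular attraction and singular repulsion compete?

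The basic singular kernel is the Coulomb kernel $K$, of size $|x|^{1-d}$. For identical particles much is known. Weaker singularities are treated in \cite{CCH} and the planar vortex kernel in \cite{FHM,JW}. Coulomb repulsion is treated in \cite{Ser} without noise and in \cite{BJW,LL} with noise, and planar attraction with noise in \cite{FJ,BJW}. Nguyen and Serfaty \cite{NS} allow attractive and non-gradient kernels without noise, and show that collisions do occur for Coulomb attraction.

Much less is known for two signs. Garroni, van Meurs, Peletier and Scardia \cite{GMPS} obtain the formal limit when the kernel is regularized on a scale that shrinks very slowly, and show that it can fail when the scale shrinks fast. Charges with annihilation on the line are treated in \cite{MPP}, and the planar Brownian system with two signs is studied in \cite{MPS}. We know of no mean-field theorem for unregularized charges of both signs in dimension three.

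In this paper we identify the limit for every Coulomb mixture in dimensions $d=2,3$. Agent $i$ has a position $X^i_t$ in the torus and a label $Y^i_t$ in a finite set $\Y$. It moves according to
\begin{equation}\label{eq:SDE}
dX^i_t=b^{Y^i_t}(X^i_t)\,dt+\frac1N\sum_{j\ne i}K^{Y^i_tY^j_t}(X^i_t-X^j_t)\,dt+\sqrt{2\sigma_{Y^i_t}}\,dW^i_t ,
\end{equation}
where the sum runs over the living agents and $K^{yz}$ equals $a_{yz}K$ plus a smooth kernel. The real matrix $(a_{yz})$ is arbitrary. An agent switches from label $y$ to label $z$ at a rate $\alpha_{yz}(x,\mu^N_t)$ which depends on its position and on the empirical measure $\mu^N_t$. When two agents with labels $y,z$ occupy the same point, they merge into one agent with label $w$ with probability $p^w_{yz}$, and both disappear with the remaining probability $p^\dagger_{yz}$. There is no cut-off, no reaction radius and no reaction rate in the model.

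The limit system is
\begin{equation}\label{eq:PDE}
\partial_t\rho^y+\diver(v^y\rho^y)=\bar\sigma_y\Delta\rho^y+(\mathcal A[\rho]\rho)^y+Q^y(\rho),\qquad v^y=b^y+\sum_zK^{yz}*\rho^z .
\end{equation}
Here $(\mathcal A[\mu]\rho)^y=\sum_z\big(\alpha_{zy}(x,\mu)\rho^z-\alpha_{yz}(x,\mu)\rho^y\big)$ describes the switching, and
\begin{equation}\label{eq:Q}
Q^y(\rho)=\frac12\sum_{z,w}k_{zw}\,p^y_{zw}\,\rho^z\rho^w-\rho^y\sum_zk_{yz}\rho^z,\qquad k_{yz}:=\max\{0,-a_{yz}-a_{zy}\}.
\end{equation}
Our main result, Theorem \ref{th:main}, states that $\mu^N_t$ converges to $\rho_t$ at an algebraic rate on every interval on which $\rho$ is smooth and positive. The diffusivities $\sigma_y$ may be fixed, or may tend to zero like a small negative power of $N$. In the second case $\bar\sigma_y=0$ and the limit is of first order, like \eqref{eq:ABRS}.

The term $Q$ is absent from the formal mean-field equation. As soon as two labels attract each other, a positive fraction of the agents collide, and the formal equation is wrong at leading order. Birth and death rates which are local functions of the densities thus arise from the interaction itself. We discuss two applications, in both of which the convergence holds for all times:
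\begin{itemize}
\item annihilating charges of two signs with mobilities $m_\pm$, for which $Q^\pm=-(m_++m_-)\rho^+\rho^-$ is the recombination law proposed by Langevin in 1903 \cite{Lan}, see also \cite{Deb};
\item repulsive followers and attractive leaders, for which the forces are not reciprocal.
\end{itemize}
Reaction terms were derived from collisions of Brownian particles without long-range forces in \cite{LN,Sz87,HR}. There the rate comes from a reaction radius tuned to $N$, and it depends on the diffusivity.

The proof compares the law of the system with a Poisson law by relative entropy, in the spirit of \cite{Yau,JW}. The obstacle is the Dirac mass in $\diver K$, and it is removed in different ways for the two signs. For an attracting pair it cancels exactly against the loss by collision. Hence we never have to prove that colliding agents are independent.

For a repelling pair nothing cancels. The agents avoid each other, the Dirac mass is never seen, and the entropy balance is left with an error of order $N$. We show that the depletion zones around the agents dissipate entropy at precisely the rate that compensates this error. No fixed fraction of the dissipation can be spared, although the same dissipation must also control the singular forces. We therefore divide it with a weight that depends on the local crowding. Trading Dirichlet energy for a soft pair potential is an idea of Dyson \cite{Dys,LY}. Two-body correctors in It\^o's formula appear in \cite{HR}, averaging in small boxes in \cite{GPV}, and the control of singular kernels by Fisher information in \cite{FHM}.

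Our method needs some noise, and the case $\sigma_y=0$ at finite $N$ remains open. We have not tried to optimize the exponents.

The paper is organized as follows. Section \ref{sec:prel} collects notation and three inequalities. Section \ref{sec:PDE} lists the assumptions and solves \eqref{eq:PDE}. Section \ref{sec:mf} defines the particle system and proves the mean-field limit. Section \ref{sec:app} contains the applications. The construction of the particle system through its collisions is given in Appendix \ref{sec:constr}.

\section{Preliminaries}\label{sec:prel}

Throughout, $d\in\{2,3\}$ and $\T=\R^d/\mathbb Z^d$. We write $|x|$ for the distance from $x$ to $0$ and $B_\varrho$ for the ball of radius $\varrho$ centred at $0$. We set $E=\T\times\Y$, and identify a measure $\mu$ on $E$ with a family $(\mu^y)_{y\in\Y}$. Its mass is $|\mu|$. As in \cite{ABRS} we use the generalized Wasserstein distance, in its dual form \cite{PR}
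\[
\Wg(\mu,\nu)=\sum_y\sup\Big\{\int\varphi\,d(\mu^y-\nu^y):\ \|\varphi\|_\infty\le1,\ \mathrm{Lip}(\varphi)\le1\Big\}.
\]

\subsection{The Coulomb kernel}

Let $g\ge1$ solve $-\Delta g=\delta_0-1$ on $\T$, and let $K=-\nabla g$. Near the origin, $K$ differs by a smooth field from
\[
K_0(x)=\frac{x}{|\mathbb S^{d-1}|\,|x|^d}.
\]
Let $\delta_\eta$ be a smooth radial probability density supported in $B_\eta$, and put $g_\eta=g*\delta_\eta$ and $K_\eta=K*\delta_\eta$. The mean value property and Newton's theorem give
\begin{equation}\label{eq:Keta}
\diver K_\eta=\delta_\eta-1,\qquad K_\eta=K\ \text{ outside }B_\eta,\qquad |K_\eta(x)|\le C|x|^{1-d}.
\end{equation}

\subsection{Configurations and coarse-grained entropy}

A configuration is a list $\omega=(\xi_1,\dots,\xi_n)$ with $0\le n\le N$ and $\xi_i=(x_i,y_i)\in E$. We write $x_{ij}=x_i-x_j$ and $\mu=\frac1N\sum_i\delta_{\xi_i}$. The space of configurations carries the measure $d\omega$ which on $E^n$ is $1/n!$ times the product of Lebesgue and counting measures. Laws are represented by symmetric densities $F$, and $H(F|\Pi)=\int F\log(F/\Pi)\,d\omega$. If $F$ and $\Pi$ have mass at most one, then $H(F|\Pi)\ge-1$.

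For a positive continuous $\rho$ on $E$ let
\[
\Pi[\rho](\omega)=e^{-N|\rho|}\prod_{i=1}^nN\rho^{y_i}(x_i).
\]
This is the Poisson law with intensity $N\rho$, restricted to $n\le N$. We write $\Pi^0=\Pi[1]$.

Let $1/h$ be an integer and divide $\T$ into \emph{boxes} of side $h$. Let $\hat\mu^y$ and $\hat\rho^y$ be the piecewise constant densities obtained by averaging over the boxes. The coarse-grained entropy of $\omega$ is
\begin{equation}\label{eq:cH}
\cH(\omega)=\sum_y\int_{\T}\Big(\hat\mu^y\log\frac{\hat\mu^y}{\hat\rho^y}-\hat\mu^y+\hat\rho^y\Big)dx .
\end{equation}

\begin{lemma}\label{le:coarse}
Let $|\rho|\le1$ and $\Pi=\Pi[\rho]$. Then $\|\hat\mu-\hat\rho\|_1\le2\sqrt{\cH}$ and $\Wg(\mu,\rho)\le C(h+\sqrt{\cH})$. Moreover, for every $F\geq 0$ of mass at most one,
\begin{equation}\label{eq:LD}
\int e^{N\cH/2}\,\Pi\,d\omega\le3^{|\Y|h^{-d}},\qquad \frac N2\int\cH F\,d\omega\le H(F|\Pi)+Ch^{-d}.
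\end{equation}
\end{lemma}

\begin{proof}
The first two bounds follow from $\cH\ge\|\sqrt{\hat\mu}-\sqrt{\hat\rho}\|_2^2$ and the Cauchy--Schwarz inequality. Let $Z$ be a Poisson variable with mean $\lambda$, and let $I=Z\log(Z/\lambda)-Z+\lambda$. Chernoff's bound gives $\mathbb P(I>u)\le2e^{-u}$, hence $\E e^{I/2}\le3$. Under the Poisson law, $N\cH$ is a sum of $|\Y|h^{-d}$ independent variables of this kind. This gives the first bound in \eqref{eq:LD}. The second follows from it by the Gibbs variational inequality.
\end{proof}

\subsection{Two consequences of a bound on the Fisher information}

The first is a local Hardy inequality.

\begin{lemma}\label{le:Hardy}
Let $0<\varrho\le\varrho'\le1/4$, and let $F\ge0$ with $\sqrt F\in H^1(B_{\varrho'})$. Then
\[
\int_{B_\varrho}|x|^{1-d}F\,dx\le C\int_{B_{\varrho'}}\big(|\nabla\log F|^2+\varrho\,(\varrho')^{-d}\big)F\,dx .
\]
\end{lemma}

\begin{proof}
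Let $u=\sqrt F$ and let $\bar u$ be its mean on $B_{\varrho'}$. The Hardy and Poincar\'e inequalities and scaling give $\int_{B_{\varrho'}}|x|^{1-d}(u-\bar u)^2\le C(\varrho')^{3-d}\int_{B_{\varrho'}}|\nabla u|^2$. Also $\int_{B_\varrho}|x|^{1-d}\bar u^2\le C\varrho(\varrho')^{-d}\int_{B_{\varrho'}}u^2$.
\end{proof}

The second allows us to treat the agents as uniformly distributed in their boxes.

\begin{lemma}\label{le:average}
Let $\mathcal C$ be a product of $n\le N$ boxes. Let $O:\mathcal C\to\R$ be bounded and measurable, and suppose that it changes by at most $C_1$ when one of the $n$ points is moved. If $\bar O$ is its mean on $\mathcal C$, then for every $F\ge0$
\[
\Big|\int_{\mathcal C}(O-\bar O)F\Big|\le CC_1h\sqrt N\,\Big(\int_{\mathcal C}F\Big)^{1/2}\Big(\int_{\mathcal C}\sum_i|\nabla_i\log F|^2F\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $\int_{\mathcal C}F=1$. By the bounded differences inequality \cite{McD}, the mean of $e^{\lambda(O-\bar O)}$ on $\mathcal C$ is at most $e^{\lambda^2nC_1^2/8}$. By the Gibbs inequality, the left-hand side is therefore at most $C_1\sqrt{n\,\mathrm{Ent}}$, where $\mathrm{Ent}$ is the entropy of $F$ relative to the uniform law. The logarithmic Sobolev inequality on an interval of length $h$ tensorizes \cite{BGL}, and gives $\mathrm{Ent}\le Ch^2\int\sum_i|\nabla_i\log F|^2F$.
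\end{proof}

\section{Well-posedness of the limit system}\label{sec:PDE}

\subsection{Main assumptions}

The following hypotheses are in force in the rest of the paper.
\begin{enumerate}[label=(H\arabic*)]
\item\label{h1} $K^{yz}=a_{yz}K+K^{yz}_{\rm reg}$ with $a_{yz}\in\R$. The fields $K^{yz}_{\rm reg}$ and $b^y$ are smooth.
\item\label{h2} The rates $\alpha_{yz}(x,\mu)\ge0$ are smooth in $x$. They and each of their $x$-derivatives are bounded uniformly in $\mu$, and $|\alpha_{yz}(x,\mu)-\alpha_{yz}(x,\nu)|\le C\,\Wg(\mu,\nu)$.
\item\label{h3} $p^w_{yz}=p^w_{zy}\ge0$ for $w\in\Y\cup\{\dagger\}$, and $\sum_{w\in\Y\cup\{\dagger\}}p^w_{yz}=1$.
\item\label{h4} The initial densities $\rho^y_0$ are smooth and positive, and $|\rho_0|=1$.
\end{enumerate}
Along with $k_{yz}$ from \eqref{eq:Q} we use
\[
r_{yz}:=\max\{0,a_{yz}+a_{zy}\}=a_{yz}+a_{zy}+k_{yz}.
\]
We call the pair of labels $(y,z)$ \emph{attracting} if $k_{yz}>0$ and \emph{repelling} if $r_{yz}>0$. We write $Q^y_+$ for the first sum in \eqref{eq:Q}. We also put $D^{yz}=\diver K^{yz}_{\rm reg}-a_{yz}$, so that $\diver K^{yz}=a_{yz}\delta_0+D^{yz}$.

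\subsection{Existence and uniqueness}

\begin{definition}
A \emph{regular solution} of \eqref{eq:PDE} on $[0,T]$ is a solution with initial datum $\rho_0$ whose components are positive and belong to $C^1([0,T];C^m(\T))$ for every $m$.
\end{definition}

The mass of a regular solution does not increase, because
\begin{equation}\label{eq:mass}
\frac d{dt}|\rho_t|=-\frac12\sum_{y,z}k_{yz}(1+p^\dagger_{yz})\int\rho^y\rho^z\,dx .
\end{equation}
For $u\in[0,\infty)^{\Y}$ let $P^y(u)=Q^y(u)-u^y\sum_za_{yz}u^z$.

\begin{proposition}\label{pr:PDE}
For any $\bar\sigma_y\ge0$, system \eqref{eq:PDE} has a unique maximal regular solution. It exists for all times if
\begin{equation}\label{eq:global}
P^y(u)\le0\quad\text{whenever }u\in[0,\infty)^{\Y}\text{ and }u^y=\max_zu^z .
\end{equation}
\end{proposition}

\begin{proof}
Expanding the divergence turns \eqref{eq:PDE} into
\begin{equation}\label{eq:noncons}
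\partial_t\rho^y+v^y\cdot\nabla\rho^y-\bar\sigma_y\Delta\rho^y=P^y(\rho)+\sum_zc_{yz}\rho^z .
\end{equation}
The coefficients $c_{yz}$ are bounded in each $C^m(\T)$ in terms of $\|\rho\|_1$, and $c_{yz}\ge0$ for $y\ne z$. The map $\rho\mapsto\nabla v$ is of order zero. For an integer $m>d/2+2$, the Moser product estimates therefore give
\[
\frac d{dt}\|\rho\|_{H^m}\le C\big(1+\|\rho\|_\infty+\|\nabla v\|_\infty\big)\|\rho\|_{H^m},
\]
and the difference of two solutions satisfies a linear inequality in $L^2$. Local existence and uniqueness follow by the energy method, as for the Euler equations in \cite[Chapter 3]{MB}. Positivity follows from the minimum principle, because the right-hand side of \eqref{eq:noncons} is at least $-C(1+\|\rho\|_\infty)\rho^y$ for $\rho\ge0$.

Since $\|\nabla v\|_\infty\le C(1+\|\rho\|_\infty)\log(e+\|\rho\|_{H^m})$, the solution can be continued as long as it is bounded. Under \eqref{eq:global}, the maximum principle for \eqref{eq:noncons} shows that $\max_y\|\rho^y_t\|_\infty$ grows at most exponentially.
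\end{proof}

\section{Derivation of the limit system from the agents}\label{sec:mf}

\subsection{The particle system and its regularization}

We start from $N$ independent agents with law $\rho_0$, and fix $\sigma_y>0$. We write $\sigma_i=\sigma_{y_i}$ and $\sigma_{yz}=\sigma_y+\sigma_z$. Switching is generated by thinning independent Poisson clocks. The noise in \eqref{eq:SDE} is additive between jumps. Hence there is a unique pathwise solution until the distance between two living agents tends to zero.

At a collision, a fair coin selects one of the two agents. With probability $p^w_{yz}$ the selected agent takes the label $w$ and the other dies. With probability $p^\dagger_{yz}$ both die. The motion then restarts. We denote by $\mu^N_t$ the empirical measure of the living agents, each with mass $1/N$.

In the \emph{regularized system}, $K$ is replaced by $K_\eta$. The kernels become $K^{yz}_\eta$, and the drift of agent $i$ is
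\[
\mathsf B_i=b^{y_i}(x_i)+\frac1N\sum_{j\ne i}K_\eta^{y_iy_j}(x_{ij}).
\]
Collisions are replaced by \emph{reactions}, which have the same outcomes and occur at rate $\frac1Nk_{y_iy_j}\delta_\eta(x_{ij})$ for each unordered pair. The \emph{location} of a reaction is the position of the selected agent. The following result is proved in Appendix \ref{sec:constr}.

\begin{proposition}\label{pr:constr}
Almost surely, whenever the distance between two living agents tends to zero, all positions converge, exactly one pair of agents meets, and this pair is attracting. The particle system is thus defined for all times. For fixed $N$ and $t$, the empirical measure of the regularized system converges in law to $\mu^N_t$ as $\eta\to0$.
\end{proposition}

Let $\cL$ be the generator of the regularized system and $\cL^*$ its adjoint with respect to $d\omega$. The reaction rate was chosen for the sake of the following identity, which follows from \eqref{eq:Keta}:
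\begin{equation}\label{eq:cancel}
\sum_i\diver_i(\mathsf B_i-b^{y_i})+\frac1N\sum_{i<j}k_{y_iy_j}\delta_\eta(x_{ij})=\frac1N\sum_{i<j}r_{y_iy_j}\delta_\eta(x_{ij})+\frac1N\sum_{i\ne j}D^{y_iy_j}(x_{ij}).
\end{equation}
For a smooth positive $\rho$ put $\phi^y=\log\rho^y$. For $\xi=(x,y)$ and $\xi'=(x',z)$ put
\[
\Theta_\eta(\xi,\xi')=K^{yz}_\eta(x-x')\cdot\nabla\phi^y(x)+D^{yz}(x-x'),
\]
and define $\Theta$ in the same way with $K^{yz}$. We compute $\cL^*\Pi[\rho]$, use \eqref{eq:cancel}, and discard the sum containing $r_{y_iy_j}$, which has a favourable sign. For $\eta\le1/N$ the result is
\begin{equation}\label{eq:adjoint}
\begin{aligned}
\frac{\cL^*\Pi[\rho]}{\Pi[\rho]}\le{}&\sum_i\frac{\sigma_i\Delta\rho^{y_i}-\diver(b^{y_i}\rho^{y_i})+(\mathcal A[\mu]\rho)^{y_i}+Q_+^{y_i}(\rho)}{\rho^{y_i}}(x_i)\\
&-\frac1N\sum_{i\ne j}\Theta_\eta(\xi_i,\xi_j)+\frac N2\sum_{y,z}k_{yz}p^\dagger_{yz}\int\rho^y\rho^z\,dx+C .
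\end{aligned}
\end{equation}
The terms with $Q_+$ and $p^\dagger$ are the gains by merging and by annihilation. The constant accounts for replacing $\delta_\eta*\rho$ by $\rho$ in these terms, and for the change of $\mu$ in one switch. Taking $\rho\equiv1$ gives
\begin{equation}\label{eq:super}
\cL^*\Pi^0\le CN\,\Pi^0 .
\end{equation}

\subsection{The mean-field limit}

We can now state the main result.

\begin{theorem}\label{th:main}
There is an absolute constant $\gamma>0$ with the following property. Assume \ref{h1}--\ref{h4}. Let $\rho$ be a regular solution of \eqref{eq:PDE} on $[0,T]$ with diffusivities $\bar\sigma_y\ge0$, and let $M\ge1$. Then there is $C$ such that, whenever
\[
1\le\La\le N^\gamma,\qquad \sigma_y\ge\frac1\La,\qquad|\sigma_y-\bar\sigma_y|\le\frac M\La\quad\text{for all }y,
\]
the particle system satisfies
\[
\sup_{t\in[0,T]}\E\,\Wg(\mu^N_t,\rho_t)\le\frac C\La .
\]
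In particular, the error is $O(N^{-\gamma})$ if $\sigma_y=\bar\sigma_y>0$ for all $y$. It is $O(\sigma)$ if $\bar\sigma_y=0$ and $\sigma_y=\sigma\in[N^{-\gamma},1]$ for all $y$.
\end{theorem}

The agents are exchangeable, with the dead ones placed in a cemetery state. The theorem therefore implies propagation of chaos \cite[Proposition 2.2]{Sz91}.

From now on $C$ may depend on the data, on $\rho$, $T$, $\bar\sigma$ and $M$, but not on $N$, $\La$, $\sigma$ or $\eta$. We may assume that $\La$ is large. We take $\eta$ as small as needed in terms of all other parameters. We use four lengths $R_0\ll R\ll h\ll\ell$, defined by
\begin{equation}\label{eq:scales}
\ell^d=\La^{-1},\qquad h^{-1}=\lceil\La^8\rceil,\qquad NR^d=\La^{-2},\qquad R_0^{d-1}=\La^{16}N^{-2}.
\end{equation}
We write $X\lesssim Y$ if $X\le C\La^{q}Y$ with an absolute exponent $q$. A quantity is \emph{negligible} if it is at most $CN\La^{-2}$. The constant $\gamma$ is chosen so small that, in the finitely many comparisons below, powers of $N$ dominate powers of $\La$. In particular, the quantities that we bound by $\lesssim N^{11/12}$ are negligible.

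Let $\Pi_t=\Pi[\rho_t]$, and let $\cH$ be given by \eqref{eq:cH} with $\rho=\rho_t$. A configuration is \emph{good} at time $t$ if $\cH\le c_0/\La$, and \emph{bad} otherwise. The constant $c_0\in(0,1)$ is fixed in Section \ref{sec:drift}. We discard the whole regularized system at the rate
\[
U=\one_{\rm bad}\,\Sigma,\qquad\Sigma=N+\frac1N\sum_{i\ne j}|K_\eta(x_{ij})| .
\]
Let $F_t$ be the density of the system which has not been discarded, and let $\pi_t=1-\int F_t\,d\omega$. Then $\partial_tF=\cL^*F-UF$. This is a finite parabolic system with smooth drifts and bounded terms of order zero, so $F$ lies in $W^{1,2}_q$ for all $q<\infty$. The theorem rests on the following estimate.

\begin{lemma}[Entropy estimate]\label{le:key}
For $t\in[0,T]$ we have $H(F_t|\Pi_t)\le CN\La^{-2}$ and $\pi_t\le C\La^{-1}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main}]
Lemmas \ref{le:coarse} and \ref{le:key} give $\int\cH F_t\,d\omega\le C\La^{-2}$. For the regularized system it follows that
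\[
\E\,\Wg(\mu,\rho_t)\le2\pi_t+C\int\big(h+\sqrt{\cH}\big)F_t\,d\omega\le C\La^{-1}.
\]
We let $\eta\to0$ and use Proposition \ref{pr:constr}.
\end{proof}

The rest of the section proves Lemma \ref{le:key}. We fix $t\le T$ and write
\[
\langle X\rangle=\int_0^t\!\!\int X\,F_\tau\,d\omega\,d\tau,\qquad u_i=\nabla_i\log F,\qquad\tilde u_i=\nabla_i\log(F/\Pi_\tau)=u_i-\nabla\phi^{y_i}(x_i).
\]
Since $\langle U\rangle=\pi_t\le1$, any quantity bounded by $C\Sigma$ contributes at most $C$ on bad configurations.

\subsection{The entropy balance}

Let $J(x,\omega')\ge0$ be bounded and measurable. Let $\mathcal J$ be the expected sum of $J(x,\omega')$ over the reactions that occur before time $t$ and before the system is discarded. Here $x$ is the location of the reaction and $\omega'$ is the configuration just after it.

\begin{lemma}\label{le:balance}
Let $\Pi$ be either $\Pi^0$ or $(\Pi_\tau)$, let $\cR=(\cL^*\Pi-\partial_\tau\Pi)/\Pi$, and let $\lambda\ge0$. Then
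\begin{multline*}
H(F_t|\Pi)+\av{\sum_i\sigma_i|\nabla_i\log(F/\Pi)|^2}+\mathcal J+\lambda\pi_t\\
\le H(F_0|\Pi)+\langle\cR\rangle+C\av{N\!\int(e^{J(x,\cdot)}-1)\,dx+\sum_i(e^{J(x_i,\cdot)}-1)}+e^\lambda\!\int_0^t\!\!\int U\Pi\,d\omega\,d\tau .
\end{multline*}
\end{lemma}

\begin{proof}
We may assume that $F$ is bounded below, by adding a small multiple of the solution with initial datum $\Pi^0$ and passing to the limit at the end. With $Z=F/\Pi$ we have
\[
\frac d{d\tau}H(F|\Pi)=\int F\cL\log Z-\int F\,\frac{\partial_\tau\Pi}\Pi-\int UF(1+\log Z).
\]
If $q(\omega,d\omega')$ is the jump kernel and $Z'=Z(\omega')$, then
\[
\cL\log Z=\frac{\cL Z}Z-\sum_i\sigma_i|\nabla_i\log Z|^2+\int\Big(\log\frac{Z'}Z-\frac{Z'}Z+1\Big)q(\omega,d\omega').
\]
The first term gives $\int\Pi\,\cL Z=\int F\,\cL^*\Pi/\Pi$. The last integrand is nonpositive, which is all we use for switches. For reactions we bound it by $-J+(e^J-1)Z'/Z$. The term $-J$ produces $\mathcal J$. The other term produces $\iint\Pi(\omega)(e^J-1)Z'\,q(\omega,d\omega')\,d\omega$. Integrating first over the configurations $\omega$ that lead to a given $\omega'$, we find the two gain terms of \eqref{eq:adjoint} with the extra factor $e^J-1$. This is the third term on the right. Finally, $-Z(1+\log Z)\le-\lambda Z+e^\lambda$.
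\end{proof}

We apply the lemma with $\Pi^0$, $J=0$ and $\lambda=0$. We have $F_0\le C^N\Pi^0$ and $\int\Sigma\,\Pi^0\,d\omega\le CN$. With \eqref{eq:super} this gives the a priori bounds
\begin{equation}\label{eq:Fisher}
\av{\sum_i\sigma_i|u_i|^2}\le CN,\qquad\av{\sum_i|u_i|^2}\le CN\La .
\end{equation}
In the sequel $\cR$ refers to $\Pi_\tau$.

\subsection{Control of the singular forces}\label{sec:drift}

Let $n_*=\lceil2Nh^d\sup_{\tau,x}\sum_y\rho^y_\tau(x)\rceil$. A box is \emph{crowded} if it contains at least $n_*$ agents, and an agent is crowded if its box is. On a crowded box $\sum_y\hat\mu^y\ge2\sum_y\hat\rho^y$. By the log-sum inequality, the entropy density in \eqref{eq:cH} is then at least $\frac16\sum_y\hat\mu^y$. Hence
\begin{equation}\label{eq:crowded}
\#\{\text{crowded agents}\}\le6N\cH .
\end{equation}

For a constant $C_0\geq1$ to be chosen, we set $c_0=1/(12C_0)$ and
\[
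\varpi(x)=\min\Big\{\frac12,\ \frac{C_0\La}N\,\#\{\text{crowded agents whose box is within distance $\ell$ of the box of }x\}\Big\}.
\]
We write $\varpi_i=\varpi(x_i)$. This is the fraction of the dissipation of agent $i$ that we spend on the singular forces. The function $\varpi$ is constant on each box, and depends on $\omega$ only through the occupation numbers of the boxes. A ball of radius $2\ell$ contains at most $CN(\ell^d+\cH)$ agents. Since $\La\ell^d=1$, \eqref{eq:crowded} gives
\begin{equation}\label{eq:varpi}
\int\varpi\,dx\le C\cH,\qquad\av{\sum_i\varpi_i}\le CN\langle\cH\rangle+1 .
\end{equation}

The error of order $N$ mentioned in the Introduction is $N\mathcal E$, where
\[
\mathcal E=\frac12\sum_{y,z}r_{yz}\int\big(\hat\mu^y\hat\rho^z+\hat\rho^y\hat\mu^z-\hat\rho^y\hat\rho^z\big)\,dx .
\]

\begin{lemma}\label{le:drift}
If $C_0$ is large enough, then
\[
\langle\cR\rangle\le N\langle\mathcal E\rangle+\av{\sum_i\varpi_i\sigma_i|\tilde u_i|^2}+CN\langle\cH\rangle+CN\La^{-2}.
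\]
\end{lemma}

\begin{proof}
We have $\cR\le C\Sigma$ and $|\mathcal E|\le C$, so it suffices to consider good configurations.

\emph{Step 1: centring.} Since $\diver K^{yz}=a_{yz}\delta_0+D^{yz}$, we have
\[
\frac{\diver((v^y-b^y)\rho^y)}{\rho^y}(x)=\int\Theta(\xi,\xi')\,d\rho(\xi')+\sum_za_{yz}\rho^z(x),\qquad\int\Theta(\xi,\xi')\,d\rho(\xi)=-\sum_ya_{yz}\rho^y(x').
\]
Moreover $\partial_\tau\Pi/\Pi=\sum_i\partial_\tau\phi^{y_i}(x_i)-N\frac d{d\tau}|\rho|$. We insert \eqref{eq:PDE} and \eqref{eq:mass}, subtract the result from \eqref{eq:adjoint}, and use $a_{yz}+a_{zy}+k_{yz}=r_{yz}$. This gives
\begin{equation}\label{eq:R}
\frac\cR N\le-\mathcal T+\sum_{y,z}r_{yz}\Big(\int\rho^z\,d\mu^y-\frac12\int\rho^y\rho^z\,dx\Big)+\int\Gamma\,d\mu+\frac CN,
\end{equation}
where
\begin{gather*}
\mathcal T=\frac1{N^2}\sum_{i\ne j}\Theta_\eta(\xi_i,\xi_j)-\iint\Theta\,d(\mu\otimes\rho+\rho\otimes\mu-\rho\otimes\rho),\\
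\Gamma^y=\frac{((\mathcal A[\mu]-\mathcal A[\rho])\rho)^y+(\sigma_y-\bar\sigma_y)\Delta\rho^y}{\rho^y}.
\end{gather*}
The sum containing $r_{yz}$ equals $\mathcal E+O(h)$. The function $\Gamma$ is $C$-Lipschitz, and satisfies $\int\Gamma\,d\rho=0$ and $\|\Gamma\|_\infty\le C(\Wg(\mu,\rho)+\La^{-1})$. By Lemma \ref{le:coarse},
\[
\int\Gamma\,d\mu\le Ch+\|\Gamma\|_\infty\|\hat\mu-\hat\rho\|_1\le C(\cH+\La^{-2}).
\]

\emph{Step 2: reduction of $\mathcal T$ to short distances.} Let $I_{ij}$ be the indicator that the box of $j$ contains at least $n_*$ agents other than $i$. It does not depend on $x_i$. We claim that on good configurations
\begin{equation}\label{eq:T}
N|\mathcal T|\le CN(\cH+\La^{-2})+C(\mathcal T_0+\mathcal T_1),
\end{equation}
with $C$ independent of $C_0$, where
\[
\mathcal T_0=\frac1N\sum_{i\ne j}(1-I_{ij})\frac{\one_{|x_{ij}|\le2\La^{-2}}}{|x_{ij}|^{d-1}},\qquad\mathcal T_1=\frac1N\sum_{i\ne j}I_{ij}\frac{\one_{|x_{ij}|\le\ell}}{|x_{ij}|^{d-1}}.
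\]
Let $\Theta'$ be $\Theta$ multiplied by a smooth cut-off which vanishes for $|x-x'|\le\La^{-2}$ and equals one for $|x-x'|\ge2\La^{-2}$. Replacing $\Theta_\eta$ and $\Theta$ by $\Theta'$ changes $N\mathcal T$ by at most $C(\mathcal T_0+\mathcal T_1+N\La^{-2})$. The Lipschitz constant of $\Theta'$ is at most $C\La^6$. So replacing $\mu,\rho$ by $\hat\mu,\hat\rho$ then changes $\mathcal T$ by at most $C\La^6h\le C\La^{-2}$.

It remains to bound $\iint\Theta'\,d(\hat\mu-\hat\rho)^{\otimes2}$. Write $\sum_y|\hat\mu^y-\hat\rho^y|=e_1+e_2$, where $e_2$ is the part carried by the boxes with more than $n_*$ agents. Then $e_1\le C$ and $e_2\le2\sum_y\hat\mu^y$, and $\|e_1\|_2^2+\|e_2\|_1\le C\cH$. Since $|x|^{1-d}$ is integrable, the terms containing $e_1$ are at most $C\cH$. In the term $e_2\otimes e_2$, the distances larger than $\ell/2$ contribute at most $C\ell^{1-d}\cH^2\le C\cH$. The distances between $\La^{-2}$ and $\ell/2$ contribute at most $C\mathcal T_1/N$, because $h\ll\La^{-2}$. This proves \eqref{eq:T}.

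\emph{Step 3: Hardy's inequality.} For $\mathcal T_0$ we apply Lemma \ref{le:Hardy} in the variable $x_i$, around $x_j$, with $\varrho=\varrho'=2\La^{-2}$. For each $i$, at most $CN\La^{-2d}$ agents $j$ with $I_{ij}=0$ lie within this distance. By \eqref{eq:Fisher},
\[
\langle\mathcal T_0\rangle\le C\La^{-2d}\av{\sum_i\big(|u_i|^2+\La^{2d-2}\big)}\le CN\La^{-2}.
\]

For $\mathcal T_1$, let $I'_i$ be the indicator that the configuration without $i$ has at most $6c_0N/\La$ crowded agents. It does not depend on $x_i$, and it equals one on good configurations by \eqref{eq:crowded}. Lemma \ref{le:Hardy} with $\varrho=\varrho'=\ell$ gives
\[
\langle\one_{\rm good}\mathcal T_1\rangle\le C\av{\sum_i\epsilon_i\big(|u_i|^2+\ell^{1-d}\big)},\qquad\epsilon_i=\frac{I_i'}N\sum_{j\ne i}I_{ij}\one_{|x_{ij}|\le\ell}.
\]
We have $C_0\La\epsilon_i\le6C_0c_0=\frac12$, and every agent counted in $\epsilon_i$ is crowded. Hence $\epsilon_i\le\varpi_i/(C_0\La)$. Using $\sigma_i\ge1/\La$, $\ell^{1-d}\le\La$ and $|u_i|^2\le2|\tilde u_i|^2+C$, we obtain
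\[
\langle\one_{\rm good}\mathcal T_1\rangle\le\frac C{C_0}\av{\sum_i\varpi_i\big(\sigma_i|\tilde u_i|^2+1\big)},
\]
again with $C$ independent of $C_0$. We choose $C_0$ large and conclude with \eqref{eq:varpi}.
\end{proof}

\subsection{The dissipation produced by repelling pairs}

We now show that the remaining dissipation compensates $N\langle\mathcal E\rangle$. For two agents $i\neq j$ with labels $y,z$ and $|x_{ij}|\le R$, we use as coordinates the separation $x=x_{ij}$ and the centre
\[
c_{ij}=c_{ji}=x_j+\frac{\sigma_z}{\sigma_{yz}}\,x_{ij}.
\]
This change of variables has unit Jacobian, and for every function $\varphi$
\begin{equation}\label{eq:coord}
\sigma_y\Delta_i+\sigma_z\Delta_j=\sigma_{yz}\Delta_x+\frac{\sigma_y\sigma_z}{\sigma_{yz}}\Delta_c,\qquad\sigma_{yz}|\nabla_x\varphi|^2\le\sigma_y|\nabla_i\varphi|^2+\sigma_z|\nabla_j\varphi|^2 .
\end{equation}

Let $\mathsf d$ be a smooth positive function on $\T\setminus\{0\}$ which equals $|x|$ on $B_{1/4}$. Fix a smooth nonincreasing $\vartheta$ with $\vartheta=1$ on $[0,\frac12]$ and $\vartheta=0$ on $[1,\infty)$. Set
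\[
\zeta=\Big(\frac{4R}{\mathsf d}\Big)^{12},\qquad S_{ij}=\sum_{l\ne i,j}\zeta(x_l-c_{ij}),\qquad\chi_{ij}=\vartheta(S_{ij}).
\]
The pair is \emph{isolated} if $|x_{ij}|\le R$ and $S_{ij}\le2$. It is \emph{close} if it is isolated and $|x_{ij}|\le R_0$. We shall use the following elementary facts.
\begin{enumerate}[label=(\alph*)]
\item\label{fa} $S_{ij}$ does not depend on the separation when the centre and the other agents are fixed.
\item\label{fb} Every other agent is at distance more than $2R$ from both members of an isolated pair. So an agent belongs to at most one isolated pair, and the centres of such pairs are $2R$-separated.
\item\label{fc} For every point $x'$, the sum of $\min\{1,\zeta(x'-c_{ij})\}$ over the isolated pairs is bounded by an absolute constant.
\end{enumerate}

We apply Lemma \ref{le:Hardy} in the separation variable, with $\varrho=R_0$ and $\varrho'=R$. Since $R_0R^{-d}\lesssim1$, facts \ref{fa} and \ref{fb} together with \eqref{eq:Fisher} give
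\begin{equation}\label{eq:close}
\av{\sum_{\rm close}|x_{ij}|^{1-d}}\lesssim N,\qquad\text{and therefore}\qquad\big\langle\#\{\text{close pairs}\}\big\rangle\lesssim N^{-1}.
\end{equation}

With an absolute constant $A_0$ fixed below, we choose in Lemma \ref{le:balance} the weight
\begin{equation}\label{eq:J}
J(x,\omega')=A_0\log\La\sum_{\text{close pairs of }\omega'}\min\{1,\zeta(x-c_{ij})\}.
\end{equation}
By \ref{fc} we have $e^J-1\lesssim J$. Also $N\int\min\{1,\zeta\}\,dx\le C$, and $\sum_l\min\{1,\zeta(x_l-c_{ij})\}\le4$ for an isolated pair. Hence \eqref{eq:close} gives
\begin{equation}\label{eq:Jcost}
\av{N\!\int(e^{J(x,\cdot)}-1)\,dx+\sum_i(e^{J(x_i,\cdot)}-1)}\lesssim N^{-1}.
\end{equation}

\begin{lemma}\label{le:gain}
With the weight \eqref{eq:J} we have
\[
\av{\sum_i(1-\varpi_i)\sigma_i|\tilde u_i|^2}+\mathcal J\ge N\langle\mathcal E\rangle-CN\langle\cH\rangle-CN\La^{-2}.
\]
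\end{lemma}

\begin{proof}
\emph{Step 1: pair densities.} Let $\varpi_{ij}=\varpi(c_{ij})$ if the ball of radius $R$ around $c_{ij}$ lies in one box, and $\varpi_{ij}=\frac12$ otherwise. For $|x_{ij}|\le R$, this number does not depend on the separation, and it is at least $\varpi_i$ and $\varpi_j$.

Fix a repelling pair of labels $(y,z)$, and let $\sum^{yz}$ denote the sum over the ordered pairs $i\ne j$ with these labels. Define functions $f$ and $\tilde f$ on $B_R$ by
\[
\int\varphi f\,dx=\frac1{N^2}\av{{\sum}^{yz}\varphi(x_{ij})\chi_{ij}},\qquad\int\varphi\tilde f\,dx=\frac1{N^2}\av{{\sum}^{yz}\varphi(x_{ij})\chi_{ij}(1-\varpi_{ij})}.
\]
Then $0\le\tilde f\le f$. On $B_R\setminus\{0\}$ we use the harmonic radial coordinate
\[
s(x)=\frac{r_{yz}}{N\sigma_{yz}}\int_{|x|}^R\frac{d\varrho}{|\mathbb S^{d-1}|\varrho^{d-1}}\in[0,\infty),\qquad\nabla s=-\frac{r_{yz}}{N\sigma_{yz}}K_0 .
\]
We write $f(s)$ and $\tilde f(s)$ for the means over the spheres on which $s$ is constant. In polar coordinates,
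\begin{equation}\label{eq:coarea}
N^2\sigma_{yz}\int_{B_R}|\nabla s|^2\varphi(s)f\,dx=Nr_{yz}\int_0^\infty\varphi(s)f(s)\,ds ,
\end{equation}
and the same holds for $\tilde f$. The weights defining $f$ and $\tilde f$ do not depend on the separation. The convexity of the Fisher information, together with \eqref{eq:coord}, \ref{fb} and \eqref{eq:Fisher}, therefore gives
\[
\int_0^\infty\Big(\frac{f'(s)^2}{f(s)}+\frac{\tilde f'(s)^2}{\tilde f(s)}\Big)ds\le C .
\]

Let $s_0=\La^{-6}$ and $s_1=4\log\La$, and let $A=B_R\setminus B_{R/2}$. On $A$ we have $s\lesssim R^{2-d}/N$, so $s\le s_0$. Let $f_A$ and $\tilde f_A$ be the means over $A$. By \ref{fb}, both are at most $T/(N|A|)\le C\La^2$. By the last display, $\sqrt f$ and $\sqrt{\tilde f}$ oscillate by at most $C\sqrt{s_0}$ on $[0,2s_0]$. Hence
\begin{equation}\label{eq:osc}
|f(s)-f_A|+|\tilde f(s)-\tilde f_A|\le C\La^{-2}\qquad\text{for }0\le s\le2s_0 .
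\end{equation}
Finally, $s(x)\ge s_0/2$ implies $|x|\le R_0$. Indeed, it gives $|x|\le C\La^7/N$ if $d=3$, and $|x|\le R\exp(-N\La^{-7}/C)$ if $d=2$.

\emph{Step 2: a lower bound for the dissipation.} Let $\beta$ be a smooth function which vanishes outside $[s_0,s_1+1]$, increases to $1$ on $[s_0,2s_0]$, equals $1$ on $[2s_0,s_1]$, and then decreases with $|\beta'|\le2$. We write
\[
2\beta'-\beta^2=2(\beta')_+-V,\qquad V:=2(\beta')_-+\beta^2\ge0 .
\]
For every vector $p$ we have $|p|^2\ge-2\beta\nabla s\cdot p-\beta^2|\nabla s|^2$. We apply this to $p=\nabla_x\log(F/\Pi)$, multiply by $\sigma_{yz}\chi_{ij}(1-\varpi_{ij})$, and sum. The term containing $\nabla_x\log\Pi$ is $\lesssim1$ by \eqref{eq:close}. In the term containing $\nabla_xF$ we integrate by parts, using $\Delta s=0$. By \eqref{eq:coord}, \ref{fb} and \eqref{eq:coarea}, and up to negligible terms,
\begin{equation}\label{eq:step2}
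\begin{aligned}
\av{\sum_i(1-\varpi_i)\sigma_i|\tilde u_i|^2}&\ge\frac N2\sum_{y,z}r_{yz}\int(2\beta'-\beta^2)\tilde f\,ds\\
&\ge\frac N2\sum_{y,z}r_{yz}\Big(2\tilde f_A-\int Vf\,ds\Big).
\end{aligned}
\end{equation}
The factor $\frac12$ appears because each pair is counted twice. The second line uses \eqref{eq:osc} and $\tilde f\le f$.

\emph{Step 3: the depletion zone.} We claim that, up to negligible terms,
\begin{equation}\label{eq:step3}
\frac N2\sum_{y,z}r_{yz}\int Vf\,ds\le\frac N2\sum_{y,z}r_{yz}f_A+\mathcal J .
\end{equation}
Let $\psi_0(s)=\int_s^\infty e^{s-s'}V(s')\,ds'$. Then $\psi_0-\psi_0'=V$ and $0\le\psi_0\le5$. Also $\psi_0=0$ beyond $s_1+1$, and $\psi_0=1+O(\La^{-4})$ on $[0,s_0]$. Let $\beta_1$ be smooth and increase from $0$ to $1$ on $[s_0/2,s_0]$, and put $\psi=\psi_0\beta_1$. Then $\psi-\psi'=V-\psi_0\beta_1'$, and \eqref{eq:osc} gives
\begin{equation}\label{eq:psi}
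\int Vf\,ds\le f_A+\int(\psi-\psi')f\,ds+C\La^{-2}.
\end{equation}

Let $\Psi(s)=\int_0^s\psi$, so that $0\le\Psi\le25\log\La$. The function $x\mapsto\Psi(s(x))$ is smooth and supported in $B_{R_0}$. It is constant on $B_\eta$ when $\eta$ is small. Consider
\[
G=\frac12\sum_{(y,z)\text{ repelling}}{\sum}^{yz}\Psi(s(x_{ij}))\chi_{ij}\ \ge0 .
\]
Only close pairs contribute to $G$. From $\partial_\tau F=\cL^*F-UF$ and $G\ge0$ we get
\[
-\langle\cL G\rangle\le\int GF_0\,d\omega\lesssim N^2R_0^d\lesssim1 .
\]
On the support of $\nabla_x\Psi(s)$, an isolated pair has relative drift $\mathsf B_i-\mathsf B_j=\frac{r_{yz}}NK_0+O(R^{1-d})$. Moreover
\[
\Big(\sigma_{yz}\Delta_x+\frac{r_{yz}}NK_0\cdot\nabla_x\Big)\Psi(s)=\sigma_{yz}|\nabla s|^2(\psi'-\psi).
\]
By \eqref{eq:coarea}, this part of $\langle\cL G\rangle$ equals $-\frac N2\sum r_{yz}\int(\psi-\psi')f\,ds$. In view of \eqref{eq:psi}, the claim follows if the rest of $\langle\cL G\rangle$ is at most $\mathcal J$ plus negligible terms. By \eqref{eq:coord} and \ref{fa}, the diffusion produces no mixed term in $\nabla\Psi$ and $\nabla\chi$. Five contributions remain.

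\emph{(i) The rest of the relative drift.} We have $|\nabla_x\Psi(s)|\lesssim N^{-1}|x|^{1-d}$. By \eqref{eq:close}, this contribution is $\lesssim R^{1-d}\lesssim N^{2/3}$.

\emph{(ii) Diffusion acting on $\chi_{ij}$, and the drift of the centre.} Where $\zeta\le1$ we have $|\nabla\zeta|\le C\zeta/R$ and $|\nabla^2\zeta|\le C\zeta/R^2$. So the diffusion terms are $\lesssim R^{-2}$ for each close pair. The drift of the centre is at most $C(R^{1-d}+N^{-1}|x_{ij}|^{1-d})$, and $|\nabla_c\chi_{ij}|\le C/R$. By \eqref{eq:close}, the total is $\lesssim R^{-1}\lesssim N^{1/2}$.

\emph{(iii) The drift of a third agent $l$.} We have $|\nabla_l\chi_{ij}|\le CR^{-1}\zeta(x_l-c_{ij})\one_{S_{ij}\le1}$, and
\[
|\mathsf B_l|\le CR^{2-2d}+\frac CN\sum_{m\ne l}\frac{\one_{|x_{lm}|\le R^2}}{|x_{lm}|^{d-1}}.
\]
By \eqref{eq:close}, the first term contributes $\lesssim N^{-1}R^{1-2d}\lesssim N^{2/3}$.

For the second term, let $\nu_l$ be the number of other agents within distance $2R$ of $x_l$. If $S_{ij}\le1$, none of them is $i$ or $j$, and each contributes at least $\zeta(x_l-c_{ij})/C$ to $S_{ij}$. Hence $|x_l-c_{ij}|\ge R(1+\nu_l)^{1/12}/C$. The centres are $2R$-separated, so the sum of $\zeta(x_l-c_{ij})$ over these pairs is at most $C(1+\nu_l)^{-3/4}$.

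Let $\nu_{lm}\ge1$ be the number of agents other than $l$ within distance $R$ of $x_m$. It does not depend on $x_l$, and $\nu_{lm}\le\nu_l$ if $|x_{lm}|\le R^2$. We apply Lemma \ref{le:Hardy} in $x_l$, with $\varrho=R^2$ and $\varrho'=R/2$. The second term then contributes
\[
\lesssim\frac1{NR}\av{\sum_{l\ne m}\nu_{lm}^{-3/4}\frac{\one_{|x_{lm}|\le R^2}}{|x_{lm}|^{d-1}}}\le\frac C{NR}\av{\sum_l\big(|u_l|^2+R^{2-d}\big)\sum_{m\neq l}\nu_{lm}^{-3/4}\one_{|x_{lm}|\le R/2}}.
\]
If the inner sum has $\nu$ nonzero terms, then $\nu_{lm}\ge\nu$ for each of them. So this sum is at most $N^{1/4}$. By \eqref{eq:Fisher}, the contribution is $\lesssim N^{1/4}R^{1-d}\lesssim N^{11/12}$.

\emph{(iv) Switches.} A switch of $i$ changes only the terms of $G$ that contain $i$. It moves the centre of such a pair by at most $R_0\ll R$. So if the pair contributes after the switch, it was close before the switch. By \eqref{eq:close}, this contribution is $\lesssim N^{-1}$.

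\emph{(v) Reactions.} Consider a reaction at the location $x$, and a pair that contributes to $G$ afterwards. If the pair contains the product of the reaction, then $\zeta(x-c_{ij})\ge1$. Otherwise $S_{ij}$ has lost one or two terms, which came from agents within distance $\eta$ of $x$. In both cases the term of $G$ belonging to this pair has increased by at most an absolute constant times $\log\La\,\min\{1,\zeta(x-c_{ij})\}$. For a suitable $A_0$, the increment of $G$ is thus at most $J$, and reactions contribute at most $\mathcal J$. This proves \eqref{eq:step3}.

\emph{Step 4: averaging in the boxes.} By \eqref{eq:step2} and \eqref{eq:step3}, it remains to bound from below
\[
2\tilde f_A-f_A=\frac{\langle O\rangle}{N^2|A|},\qquad O={\sum}^{yz}\one_A(x_{ij})\,\chi_{ij}\,(1-2\varpi_{ij}).
\]
All terms of $O$ are nonnegative. Fix the label and the box of every agent. This defines a product of boxes $\mathcal C$, on which $\hat\mu$ and the function $\varpi$ are fixed.

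Moving one agent inside its box changes $O$ by at most $C$. To see this, compare both values with the one obtained by omitting this agent from all pairs and from all sums $S_{ij}$. At most two terms contain it, and the change in the other terms is bounded by \ref{fc}. Let $\bar O$ be the mean of $O$ on $\mathcal C$. Lemma \ref{le:average}, the Cauchy--Schwarz inequality and \eqref{eq:Fisher} give
\begin{equation}\label{eq:block}
\frac{|\langle O-\bar O\rangle|}{N^2|A|}\le\frac{Ch\sqrt N\sqrt{N\La}}{N^2|A|}\le C\La^{-2}.
\end{equation}

To bound $\bar O$ we regard the agents as independent and uniform in their boxes. Take two agents with labels $y,z$ in a box that is not crowded. With probability at least $(1-\La^{-2})|A|h^{-d}$, we have $x_{ij}\in A$ and $x_j$ is farther than $N^{-1/10}$ from the boundary of the box. Then $\varpi_{ij}$ is the value of $\varpi$ on the box. Moreover $1-\chi_{ij}\le2\sum_{l\neq i,j}\min\{1,\zeta(x_l-c_{ij})\}$. Separating the agents inside and outside the box, we see that the conditional mean of the right-hand side is at most
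\[
Cn_*R^dh^{-d}+CN(RN^{1/10})^{12}\le C\La^{-2}.
\]
The box contains at least $N^2h^{2d}\hat\mu^y\hat\mu^z-n_*$ such ordered pairs. Let $\Omega_0$ be the union of the boxes that are not crowded. On $\Omega_0$ the densities $\hat\mu^y$ are bounded, so
\[
\frac{\bar O}{N^2|A|}\ge\int_{\Omega_0}\hat\mu^y\hat\mu^z\,dx-C\int\varpi\,dx-C\La^{-2}.
\]
We also have $\int_{\Omega_0}|\hat\mu-\hat\rho|^2\,dx\le C\cH$. With \eqref{eq:crowded} and \eqref{eq:varpi} this yields
\[
\frac{\bar O}{N^2|A|}\ge\int_{\T}\big(\hat\mu^y\hat\rho^z+\hat\rho^y\hat\mu^z-\hat\rho^y\hat\rho^z\big)\,dx-C\cH-C\La^{-2}.
\]
Together with \eqref{eq:step2}, \eqref{eq:step3} and \eqref{eq:block}, this proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{le:key}}

We apply Lemma \ref{le:balance} with $\Pi_\tau$, the weight \eqref{eq:J}, and $\lambda=c_0N/(10\La)$. Initially,
\[
H(F_0|\Pi_0)=\log\big(N!\,e^NN^{-N}\big)\le1+\log N .
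\]
The kernel $|x|^{1-d}$ belongs to $L^{4/3}(\T)$, so the norm of $\Sigma$ in $L^{4/3}(\Pi_\tau)$ is at most $CN$. H\"older's inequality and \eqref{eq:LD} give
\[
e^\lambda\int U\Pi_\tau\,d\omega\le CN\exp\Big(\frac{c_0N}{10\La}+Ch^{-d}-\frac{c_0N}{8\La}\Big)\le C .
\]

We now insert \eqref{eq:Jcost} and Lemmas \ref{le:drift} and \ref{le:gain}. The two parts of the dissipation add up to the whole, and the terms $N\langle\mathcal E\rangle$ cancel. Using \eqref{eq:LD} once more, we obtain
\[
H(F_t|\Pi_t)+\frac{c_0N}{10\La}\,\pi_t\le CN\langle\cH\rangle+CN\La^{-2}\le C\int_0^tH(F_\tau|\Pi_\tau)\,d\tau+CN\La^{-2}.
\]
Gronwall's lemma gives $H(F_t|\Pi_t)\le CN\La^{-2}$. Since $H(F_t|\Pi_t)\ge-1$, the same inequality then gives $\pi_t\le C\La^{-1}$.\qed

\section{Applications}\label{sec:app}

\subsection{Charges of two signs}

Let $\Y=\{+1,-1\}$ and $K^{yz}=m_y\,yz\,K$, with mobilities $m_\pm>0$. There is no switching, and colliding charges annihilate. Then $k_{+-}=m_++m_-$ and $k_{++}=k_{--}=0$. System \eqref{eq:PDE} becomes
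\begin{equation}\label{eq:PNP}
\partial_t\rho^\pm+\diver\Big(\rho^\pm\big(b^\pm\pm m_\pm K*(\rho^+-\rho^-)\big)\Big)=\bar\sigma_\pm\Delta\rho^\pm-(m_++m_-)\rho^+\rho^- .
\end{equation}
For $d=3$ this is the drift-diffusion-Poisson system with Langevin recombination. For $d=2$ and $\bar\sigma_\pm=0$ it is a two-sign system of the type studied in \cite{GMPS}, with an additional annihilation term.

\begin{corollary}
For smooth positive initial data and any $\bar\sigma_\pm\ge0$, system \eqref{eq:PNP} has a global regular solution, and Theorem \ref{th:main} applies for every $T$. The number $\mathcal N_t$ of collisions up to time $t$ satisfies
\[
\sup_{t\le T}\E\,\Big|\frac{\mathcal N_t}N-(m_++m_-)\int_0^t\!\!\int\rho^+\rho^-\,dx\,d\tau\Big|\le\frac C\La .
\]
\end{corollary}

\begin{proof}
Here $P^\pm(u)=-u^\pm(m_+u^++m_-u^-)$, so \eqref{eq:global} holds. The last claim follows from $|\mu^N_t|=1-2\mathcal N_t/N$ and \eqref{eq:mass}.
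\end{proof}

\subsection{Repulsive followers and attractive leaders}

Let $\Y=\{\fo,\lea\}$, and let $K^{y\fo}=K$ and $K^{y\lea}=-aK$ with $a>0$. This is a Coulomb version of the aggregation experiment of \cite{ABRS}. Every collision involves a leader, and we let it produce one leader. We write $\alpha_{\fo}=\alpha_{\fo\lea}$ and $\alpha_{\lea}=\alpha_{\lea\fo}$. We take $b^y=0$, although steering drifts could be added. Then $k_{\lea\lea}=2a$ and $k_{\fo\lea}=(a-1)_+$. With vanishing noise, system \eqref{eq:PDE} becomes
\begin{equation}\label{eq:LF}
\begin{aligned}
\partial_t\rho^{\fo}+\diver(v\rho^{\fo})&=-\alpha_{\fo}(x,\rho)\rho^{\fo}+\alpha_{\lea}(x,\rho)\rho^{\lea}-(a-1)_+\,\rho^{\lea}\rho^{\fo},\\
\partial_t\rho^{\lea}+\diver(v\rho^{\lea})&=\phantom{-}\alpha_{\fo}(x,\rho)\rho^{\fo}-\alpha_{\lea}(x,\rho)\rho^{\lea}-a\,(\rho^{\lea})^2,
\end{aligned}
\end{equation}
where $v=K*(\rho^{\fo}-a\rho^{\lea})$.

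\begin{corollary}
For every $a>0$ and smooth positive initial data, system \eqref{eq:LF} has a global regular solution. If $\sigma_{\fo}=\sigma_{\lea}=N^{-\gamma}$, then $\sup_{t\le T}\E\,\Wg(\mu^N_t,\rho_t)\le C_TN^{-\gamma}$ for every $T$.
\end{corollary}

\begin{proof}
We have $P^{\lea}(u)=-u^{\lea}u^{\fo}$ and $P^{\fo}(u)=-u^{\fo}\big(u^{\fo}-\min\{a,1\}u^{\lea}\big)$, so \eqref{eq:global} holds.
\end{proof}

In this example the merging of leaders exactly offsets the compression caused by their mutual attraction. The densities therefore never blow up, however large $a$ is.

\appendix

\section{Construction of the particle system}\label{sec:constr}

We prove Proposition \ref{pr:constr}. We fix $N$, $\sigma$ and a time interval $[0,T]$. Constants may now depend on them, but not on $\eta$. No system is discarded in this appendix.

By \eqref{eq:super} and the comparison principle, the density of the regularized system is bounded by $C$. Hence
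\begin{equation}\label{eq:occ}
\E\int_0^T\varphi(\omega_\tau)\,d\tau\le C\int\varphi\,d\omega\qquad\text{for every }\varphi\ge0 .
\end{equation}
In particular the drifts are bounded in $L^{4/3}(\mathbb P\otimes d\tau)$, and the expected number of jumps in a time interval is at most $C$ times its length. We need three estimates, in which $\eta<\delta'<\delta$ are small.

\emph{(a) Two different pairs of living agents are simultaneously within distance $\delta$ with probability at most $C\delta^2$.} The pairs may share an agent. Let $\varphi\ge0$ be a smooth bump equal to one on $B_1$. Consider $\varphi(x_{ij}/\delta)\varphi(x_{lm}/\delta)$, multiplied by the indicator that these agents are alive. This function does not increase at jumps. Its diffusion and drift terms have integral at most $C(\delta^{2d-2}+\delta^d)$. The claim follows from optional stopping and \eqref{eq:occ}.

\emph{(b) A pair of living agents whose labels are not attracting comes within distance $\delta'$ with a probability that tends to zero with $\delta'$, uniformly in $\eta$.} Consider $g_\eta(x_{ij})$, multiplied by the indicator that both agents are alive and their labels are not attracting. The diffusion and the mutual Coulomb drift contribute
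\[
\sigma_{yz}(1-\delta_\eta)-\frac{r_{yz}}N|K_\eta|^2\le C .
\]
The other drifts contribute at most $C\Xi$, where
\[
\Xi=|x_{ij}|^{1-d}\Big(1+\sum_{l\ne i,j}\big(|x_{il}|^{1-d}+|x_{jl}|^{1-d}\big)\Big).
\]
Jumps contribute at most $Cg_\eta(x_{ij})\big(1+\sum_{l\neq i,j}(\delta_\eta(x_{il})+\delta_\eta(x_{jl}))\big)$. All these bounds are integrable uniformly in $\eta$. By optional stopping and \eqref{eq:occ}, the probability is at most $C/\inf_{B_{\delta'}}g_\eta$.

\emph{(c) The probability that two agents come within distance $\delta'$, and are later both alive at distance at least $\delta$, is at most $C\delta+o(1)$ as $\delta'\to0$, uniformly in $\eta$.} By (b), we may assume that their labels $y,z$ are attracting when they first come within distance $\delta'$. We stop when their distance reaches $\delta$, or when one of them switches or reacts with a third agent. By \eqref{eq:occ}, the last two events occur first with probability at most $C\delta^d$. The function $\varphi=\exp\big(-k_{yz}g_\eta/(N\sigma_{yz})\big)$ satisfies
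\[
\sigma_{yz}\Delta\varphi-\frac{k_{yz}}NK_\eta\cdot\nabla\varphi-\frac{k_{yz}}N\delta_\eta\varphi=-\frac{k_{yz}}N\varphi\le0 .
\]
We apply optional stopping to $\varphi(x_{ij})$, set to zero once the pair has reacted. The other drifts contribute at most $C\varphi\,\Xi$. The integral of $\Xi$ over $\{|x_{ij}|\le\delta\}$ is at most $C\delta$, and $\sup_{B_\delta}\varphi\le C\inf_{\partial B_\delta}\varphi$. So the pair reaches distance $\delta$ with probability at most
\[
C\delta+\frac{\sup_{B_{\delta'}}\varphi}{\inf_{\partial B_\delta}\varphi}.
\]
The quotient tends to zero with $\delta'$, which proves (c).

We now let $\eta\to0$. The paths, frozen at the time of death, are tight in the uniform topology because of the bound on the drifts. By Skorokhod's theorem we may assume that, along a subsequence, they converge almost surely, together with the Brownian motions, the clocks, the variables that decide the outcomes, and the times and types of the jumps. By \eqref{eq:occ}, a clock rings while some pair is within distance $\delta$ with probability $O(\delta^d)$. It rings within time $\delta$ after a reaction with probability $O(\delta)$. So in the limit no clock rings at a reaction time, and the switches obey the thinning rule.

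In the limit, every reaction takes place between two agents at the same point with attracting labels. By (a), no other pair meets at that time. Conversely, two agents cannot meet and both survive. They cannot stay together during a time interval, by \eqref{eq:occ}. By (c), they separate to a distance larger than $\delta$ with probability at most $C\delta$. This probability increases as $\delta$ decreases, so it is zero.

Between the jump times the living agents are therefore at distinct points, and the limit solves \eqref{eq:SDE}. It is thus the pathwise solution described in Section \ref{sec:mf}, and it has the stated properties. Its law does not depend on the subsequence. Since a jump at a given time $t$ has probability zero, the empirical measures at time $t$ converge in law.\qed

\end{document}
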